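\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}{\noindent Proof.\quad}
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}
\title{Crystalline order and the low temperature expansion of the
two-dimensional one-component plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional one-component plasma at a fixed large coupling $\beta$, in the
thermodynamic limit. We prove that, for some $\gamma>0$, all but a fraction $\exp(-\beta^\gamma)$
of the points of the plasma are centres of defect-free triangular crystals of radius
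$\exp(\beta^\gamma)$. We also prove that the bulk free energy has a complete asymptotic expansion
in powers of $1/\beta$, given by lattice dynamics. Vacancies, dislocations and grain boundaries are
all allowed. The only information used about the ground state is the recently obtained universal
optimality of the triangular lattice.
\end{abstract}

\section{Introduction}

In the two-dimensional one-component plasma, $N$ unit charges repel one another logarithmically
inside a uniform background of the opposite sign. At unit density and coupling $\beta$ the
Boltzmann factor is proportional to
\begin{equation}\label{B}
\prod_{i=1}^N e^{-\beta\pi|y_i|^2/2}\prod_{i<j}|y_i-y_j|^\beta .
\end{equation}
For $\beta=2m$ this is the squared modulus of a Laughlin wave function. For $\beta=2$ it is the
eigenvalue density of the Ginibre ensemble, and the model can be solved. Fischmann and Forrester
\cite{FF} solved the same case on a spherical annulus, in order to test properties expected at
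general $\beta$. One of these is the expansion
$\log Z_N\sim A_\beta N+B_\beta N^{1/2}+\frac{\chi}{12}\log N$ of \cite{JMP}.

Away from $\beta=2$ the basic question concerns the first term, and the bulk state whose free
energy it is. The constant $A_\beta$ exists and does not depend on the confinement
\cite{LS,BBNY}, and at high temperature the plasma is a fluid \cite{BL}. Simulations indicate
freezing into a triangular crystal near $\beta=140$ \cite{CLWH}, and the harmonic theory of this
crystal goes back to \cite{AJ}. The picture has been disputed. Moore and P\'erez-Garrido \cite{MP}
argued that defects proliferate at every temperature, and predicted that crystalline order extends
only over distances of order $\beta^{1/2}$.

The ground state has been identified very recently. The preprint \cite{OA} proves that the
triangular lattice is universally optimal. Uniqueness is studied in \cite{FP}, and a rigidity
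estimate for well separated charges is announced in \cite{MS}. The Gibbs measure concentrates near
ground states as $\beta\to\infty$ \cite{SS}, but an energy estimate of this kind has a natural
limit. The thermal energy per particle is of order $1/\beta$, which is enough to pay for a defect
in every region of diameter $\beta^{1/2}$. To go further one must show that this energy is carried
by the lattice vibrations.

That is what we do here. Theorem \ref{T2} says that for every large $\beta$, as $N\to\infty$, all
but a fraction $\exp(-\beta^\gamma)$ of the points of the plasma are centres of disks of radius
$\exp(\beta^\gamma)$ in which the particles form a single perfect crystal. In particular the
prediction of \cite{MP} for the correlation length is false. Theorem \ref{T1} gives the free
energy to all orders,
\begin{equation}\label{main}
-A_\beta\ \sim\ \beta w_\triangle+\log\frac{\beta}{2\pi}
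+\frac12\big\langle\log\det D(k)\big\rangle+\sum_{j\ge1}c_j\beta^{-j},\qquad\beta\to\infty .
\end{equation}
Here $w_\triangle=-0.66055\ldots$ is the energy per particle of the triangular lattice, $D(k)$ is
its dynamical matrix, and the average is over the Brillouin zone. We do not prove order at
infinite distance, so the existence of a freezing transition remains open.

Order at positive temperature has been proved in models with restricted defects \cite{HMR} and in
harmonic models with dislocations \cite{GT}. Low temperature expansions in the presence of a
continuous symmetry go back to \cite{BFLLS}. The difficulty for the plasma is that a configuration
with dislocations has no global labelling by lattice sites, while cutting it into labelled pieces
costs a free energy proportional to the length of the cuts. We avoid cutting. We generate the law
of the particles from Brownian motions, as in \cite{Fo,Le}, and in each defect-free region we use
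the same Brownian motions to drive a perfect anharmonic crystal. Subtracting its displacements
leaves a cooled configuration, to which a ground state inequality applies. The error is governed
by the number of regions, and depends only logarithmically on their size. Equations for optimal
drifts have been used in field theory by Barashkov and Gubinelli \cite{BG}, and our use of lattice
charts together with the rigidity theorem of \cite{FJM} follows Theil \cite{Th}.

Section 2 splits the energy and derives the ground state inequality. The perfect crystal is
constructed in Section 3 and compared with the plasma in Section 4. The consequences for the free
energy and for the particles are drawn in Sections 5 and 6.

\section{The plasma system}

\subsection{Splitting of the energy}

Let $\Omega$ be the disk of area $N$ centred at the origin, let $g(x)=-\log|x|$, and put
$$
U=\sum_{i<j}g(y_i-y_j)-\sum_i\int_\Omega g(y_i-x)\,dx+\frac12\int_\Omega\int_\Omega g(x-x')\,dx\,dx'.
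$$
The soft wall $\zeta(y)=\frac\pi2|y|^2+\int_\Omega(g(y-x)-g(x))\,dx$ vanishes in $\Omega$ and is
positive outside. The partition function of (\ref{B}) is
$$
Z_N=\frac1{N!}\int e^{-\beta(U+\sum_i\zeta(y_i))}\,dy_1\cdots dy_N,\qquad
A_\beta=\lim_{N\to\infty}\frac1N\log Z_N .
$$
By the large deviation principle for the empirical measure \cite{HP}, there is an event
$\mathcal M$ of probability at least $1-e^{-N^{3/2}}$ on which only $o(N)$ particles lie outside
$\Omega$.

Let $\Lambda$ be the triangular lattice of density one, and $a_0$ its spacing. Fix
$\nu\in(0,\frac1{10})$. Throughout, $L$ is an integer with
$$
\beta^{100}\le L\le\exp(\beta^{\gamma_0}),\qquad \lambda:=\log L .
$$
We write $X\lesssim Y$, or $X=\tilde O(Y)$ for a two-sided bound, if $X\le C\lambda^CY$ with an
absolute constant $C$. We take $\gamma_0>0$ so small, and $\beta$ so large, that each of the
finitely many such factors we meet is less than $\beta^{\nu/2}$. A quantity is {\it negligible} if
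it is $O(e^{-c\lambda^2})$. The symbol $o(N)$ refers to fixed $\beta$ and $L$.

Let $\eta$ be the radial probability density obtained by cutting off $e^{-|x|^2/2\lambda^2}$
smoothly between the radii $\lambda^2/2$ and $\lambda^2$. By Newton's theorem
$v:=g-g*\eta*\eta$ is nonnegative and has range $R:=2\lambda^2$. Without the cutoff it would be
\begin{equation}\label{vs}
v_*(x)=\frac12\int_{1/4\lambda^2}^\infty e^{-\alpha|x|^2}\,\frac{d\alpha}\alpha ,
\end{equation}
and each fixed Schwartz norm of $v-v_*$ is negligible. With
$\varphi=g*\eta*(\sum_i\delta_{y_i}-1_\Omega)$ we have
\begin{equation}\label{split}
U=\sum_{i<j}v(y_i-y_j)-\sum_iv*1_\Omega(y_i)+\frac12\int_\Omega v*1_\Omega
-\frac N2\,g*\eta*\eta(0)+\frac1{4\pi}\int|\nabla\varphi|^2 .
\end{equation}
For the lattice itself the last term is negligible per particle. Thus, with
$s_\triangle=\frac12\sum_{z\in\Lambda\setminus0}v(z)$, Ewald's formula says that
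$w_\triangle-(s_\triangle-\frac12\int v-\frac12g*\eta*\eta(0))$ is negligible.

Write $Y$ for the set of particles in $\Omega$, and $S(Y)=\sum_{\{y,y'\}\subset Y}v(y-y')-Ns_\triangle$.
Let $\psi$ be any Lipschitz function supported in $\Omega$ at distance more than $R$ from the
boundary. Since $\int|\nabla(\varphi-\psi)|^2\ge0$, (\ref{split}) gives for large $N$
\begin{equation}\label{dual}
U\ge N(w_\triangle-L^{-1})+S(Y)+\sum_{y\in Y}\eta*\psi(y)-\int\psi-\frac1{4\pi}\int|\nabla\psi|^2 .
\end{equation}

\subsection{The cost of defects}

Two points of a configuration $X$ are {\it neighbours} if their distance is less than $3a_0/2$. If
$x$ has exactly six neighbours, let $\sigma(x)$ be their $\ell^2$ distance from the vertices of the
closest regular hexagon with centre $x$ and radius $a_0$. Call $x$ {\it regular} if it has six
neighbours and $\sigma(x)\le\delta$, where $\delta$ is a small absolute constant.

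The {\it cells} are the fundamental parallelograms of $3\Lambda$. Let $n(q)$ be the number of
points in the cell $q$, and call $q$ {\it bad} if it is empty or contains an irregular point. Put
$$
\cD(X)=\sum_{x\ {\rm regular}}\sigma(x)^2+\sum_{q\ {\rm bad}}\big(1+n(q)^2\big).
$$
The sums run over one period if $X$ is periodic, and over the cells meeting $\Omega$ if
$X\subset\Omega$. From now on functions on $\Lambda$ are identified with their piecewise affine
interpolations.

\begin{proposition}\label{chart}
Let $x\in X$ be at distance at least $10r\ge100$ from the bad cells. There is a piecewise affine,
orientation preserving, $1.01$-bi-Lipschitz map $f$ on $B(0,r)$, with $f(0)=x$, such that the points
of $X$ in its image are exactly the images of lattice points. It is unique up to rotations of
$\Lambda$.
\end{proposition}

\pf Near $x$ the triangles of mutual neighbours form a surface in which every vertex has degree
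six. If they are given the equilateral metric the surface is flat, so it is the image of
$B(0,5r)$ under a local isometry. The resulting map into the plane is locally
$(1+C\delta)$-bi-Lipschitz, and hence bi-Lipschitz with the same constant on $B(0,r)$ \cite{Jo}.
The six triangles at a regular point contain no points of $X$ other than their vertices. \epf

We call $f$ a {\it chart}. The result that we take from \cite{OA} is the following.

\medskip\noindent{\bf Universal optimality.} {\it For every $\alpha>0$ and every periodic
configuration $X$ of density one, the average over $x\in X$ of
$\sum_{x'\ne x}e^{-\alpha|x-x'|^2}$ is at least $\sum_{z\in\Lambda\setminus0}e^{-\alpha|z|^2}$.}
\medskip

We show that it implies a linear stability estimate, with no assumption of separation.

\begin{proposition}\label{stab}
There is an absolute constant $c_*>0$ such that, if $X$ is $3n\Lambda$-periodic with $M=9n^2$
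points per period, then its $v$-energy per period is at least $Ms_\triangle+c_*\cD(X)$. Moreover,
if $X\subset\Omega$ has $N-o(N)$ points then
\begin{equation}\label{st}
S(X)\ge c_*\cD(X)-o(N).
\end{equation}
\end{proposition}

\pf For a function $F$ on $[0,\infty)$ put
$$
\cL_X(F)=\sum_{x\ {\rm in\ a\ period}}\Big(\sum_{x'\ne x}F(|x-x'|^2)-\sum_{z\ne0}F(|z|^2)\Big).
$$
Let $n_0$ be the number of empty cells, $\cD'=\cD-n_0$, and let $\Sigma$ be the sum of
$|x-x'|-a_0$ over pairs of regular neighbours.

The triangles of regular mutual neighbours have disjoint interiors, and there are $2M+O(\cD')$ of
them. Expanding each area in the side lengths, their total area is $M+c\Sigma+O(\cD')$. They miss a
fixed part of every empty cell, and they cover everything not within a fixed distance of a bad
cell. Therefore
\begin{equation}\label{area}
-C\cD\le\Sigma\le-cn_0+C\cD' .
\end{equation}

We next show that, for an absolute constant $K$,
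\begin{equation}\label{apr}
|\cL_X(F)|\le C\cD(X)\max_{j\le2}\sup_t(1+t)^K|F^{(j)}(t)| .
\end{equation}
For $r\ge1$, the number of pairs $(x,x')$ or $(x,z)$ of length at most $r$, with $x$ within $Cr$ of
a bad cell, is $O(r^C\cD)$. These pairs can be discarded. The others are matched by the chart $f_x$
at $x$, and contribute $F(|f_x(z)-x|^2)-F(|z|^2)$. Fix a chain of lattice triangles from $0$ to
$z$. Then $|f_x(z)-x|^2$ is a smooth function of the side lengths of its image, with derivatives
$O(|z|^C)$. Expand to first order in these lengths, sum over $x$, and average over the six choices
of chart. The remainders are controlled by $\sum\sigma^2$. In the linear part each side of the
chain runs over all edges equally often, apart from $O(|z|^C\cD)$ of them, and so produces a
multiple of $\Sigma$. Now (\ref{area}) gives (\ref{apr}).

There is also a smooth $F_0$ of compact support with
\begin{equation}\label{F0}
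\cL_X(F_0)\ge\cD(X).
\end{equation}
To construct it take $F_1\ge0$ supported in $\sqrt t<1.6a_0$ and comparable to $(\sqrt t-a_0)^2$
for $\sqrt t\le3a_0/2$. Take $0\le F_2\le1$ and $F_3$ supported in $\sqrt t<3a_0/2$, equal to $1$
and to $\sqrt t-a_0$ respectively for $|\sqrt t-a_0|\le a_0/10$. Then
$-\cL_X(F_2)\ge\sum_x(6-\deg x)$, where $\deg x$ is the number of neighbours.

Call a pair of neighbours wrong if its length differs from $a_0$ by more than $\delta'\ll\delta$.
A point with no wrong pair within distance $20$ has $\deg x\le6$. If its degree is six it is
regular, and $\sigma(x)^2$ is bounded by a constant times the nearby terms of $\cL_X(F_1)$. The
other points contribute to $\cD'$ and to $\sum\deg x$ at most a constant times the number of wrong
pairs, because a cell contains at least $c\,n(q)^2-C$ wrong pairs. Hence
$\cL_X(C_1F_1-F_2)\ge c\cD'$ for large $C_1$. As $\cL_X(F_3)=2\Sigma+O(\cD')$, (\ref{area}) shows
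that a combination of $F_1,F_2,F_3$ satisfies (\ref{F0}).

We claim that $\int_1^2\cL_X(e^{-\alpha t})\,d\alpha\ge c\cD(X)$. If not, (\ref{apr}) lets us
extract from a sequence of functionals $\cL_X/\cD(X)$ a limit $\cL$, a tempered distribution
supported in $[0,\infty)$, with $\int_1^2\cL(e^{-\alpha t})\,d\alpha=0$. By universal optimality
the integrand is nonnegative. So the Laplace transform of $\cL$ vanishes on an interval, and
$\cL=0$. This contradicts (\ref{F0}).

The other values of $\alpha$ in (\ref{vs}) contribute nonnegatively, and (\ref{apr}) applies to
$v-v_*$. This proves the periodic statement. For (\ref{st}), place $\Omega$ in a torus of area
$O(N)$ and add the points of $\Lambda$ at distance more than $2R$ from $\Omega$. Restore density
one by adding $o(N)$ points at centres of distinct triangles of this outer lattice. The energy of
the added points is $(M-N)s_\triangle+o(N)$. \epf

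\section{The perfect crystal}

\subsection{A local form of the energy}

Let $\kappa_z$ be the piecewise affine function equal to $1$ at $z$ and $0$ at the other sites. For
a deformation $f$ of $\Lambda$ and a Lipschitz function $\Phi$ put $\Phi_z=\int\kappa_z\Phi$ and
\begin{align*}
s_z(f)&=\frac12\sum_{z'\ne z}v(f(z')-f(z))-s_\triangle,\qquad\omega_z(f)=\int\kappa_z\det\nabla f,\\
J_z(f,\Phi)&=\int\Big((\Phi-\Phi_z)\big(\eta(f-f(z))-\kappa_z\big)
-\frac{\kappa_z}{4\pi}|(\nabla f)^{-T}\nabla\Phi|^2\Big)\det\nabla f,\\
e_z(f,\Phi)&=s_z(f)+J_z(f,\Phi)-\Phi_z\big(\omega_z(f)-1\big).
\end{align*}
By a change of variables, $\sum_z(e_z-s_z)$ is the sum of the last three terms of (\ref{dual}) for
$\psi=\Phi\circ f^{-1}$.

The functions $s_z,\omega_z,J_z$ are invariant under rigid motions of $f$, and depend only on
$\nabla f$ and $\nabla\Phi$ in $B(z,2R)$. We write $|\cdot|_z$ for the $L^2$ norm on this disk.
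The function $J_z$ is a concave quadratic polynomial in $\nabla\Phi\in L^2$ with no constant term.
Its coefficients, and $s_z$ and $\omega_z$, have derivatives $\lesssim1$ of each fixed order on the
set of $1.1$-bi-Lipschitz $f$. The corresponding Taylor estimates hold between any two
$1.05$-bi-Lipschitz maps, since when the maps are far apart each term can be bounded separately.

In the rest of this section displacements $u$ are $L\Lambda$-periodic. Their Coulomb energy per
period is, up to a constant,
$$
\cH(u)=\max_\Phi\sum_ze_z({\rm id}+u,\Phi)=\sum_zs_z({\rm id}+u)+\frac1{4\pi}\int|\nabla\varphi_u|^2 .
$$
Here $\varphi_u=\sum_zG*\eta(\cdot-z-u(z))$, with $G$ the periodic Green function of mean zero. The
maximum is attained at $\Phi_u=\varphi_u\circ({\rm id}+u)$. Both $\varphi_0$ and $\cH(0)$ are
negligible, and $\nabla\cH(0)=0$ by symmetry. The Hessian $D=\cH''(0)$ annihilates constants, and
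for $k\neq0$ its symbol is the dynamical matrix
\begin{equation}\label{Dk}
D(k)=2\pi\lim_{t\downarrow0}\sum_{p}\Big(\Pi(k+p)e^{-t|k+p|^2}-\Pi(p)e^{-t|p|^2}\Big).
\end{equation}
The sum is over the reciprocal lattice, $\Pi(p)=pp^T/|p|^2$ and $\Pi(0)=0$. The trace of $D(k)$ is
$2\pi$.

Expanding Proposition \ref{stab} to second order and using Korn's inequality gives
\begin{equation}\label{korn}
\sum_zs_z''({\rm id})[w,w]\ge c\|\nabla w\|^2 .
\end{equation}
Let $\varphi'_w$ be the linearization of $\varphi_u$ at $u=0$, and put
$$
\|w\|_D^2=\langle w,Dw\rangle,\qquad\tn w=\sup|w|+\sup|\varphi'_w| .
$$
From (\ref{korn}) we get $\|\nabla w\|+\|\nabla\varphi'_w\|\le C\|w\|_D$ for $w$ of mean zero. In
particular $c|k|^2\le D(k)\le2\pi$ in the Brillouin zone. For such $w$ we also have
$\|\Delta\varphi_w'\|\lesssim\|\nabla w\|$, so the Cauchy--Schwarz inequality in Fourier space
gives
\begin{equation}\label{sup}
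\tn w\lesssim\|w\|_D .
\end{equation}

\begin{proposition}\label{hess}
On the set $\tn u\le\beta^{-1/4}$ the following hold. Up to a negligible term,
$\|\Phi_u\|_{W^{1,\infty}}\lesssim\tn u$. The map $u\mapsto\nabla\Phi_u$ has Lipschitz constant
$\lesssim1$ from $\|\cdot\|_D$ to $L^2$. For each $j\ge0$,
\begin{equation}\label{der}
|\cH^{(j+2)}(u)[u_1,\dots,u_j,w,w']|\le C_j\lambda^{C_j}\,\tn{u_1}\cdots\tn{u_j}\,\|w\|_D\|w'\|_D .
\end{equation}
\end{proposition}

\pf For $j\ge2$ the lattice sums of $|\nabla^jG*\eta|$ are $O(\lambda)$. Taylor's formula then
shows that $u\mapsto\varphi_u$ is smooth from $\tn\cdot$ to each $C^r$, with derivatives
$\lesssim1$. So the same is true of $u\mapsto\Phi_u\in W^{1,\infty}$.

Write $E=\sum_ze_z$. Differentiating the equation $E_\Phi=0$ gives
$$
\Phi_u'[w]=(-E_{\Phi\Phi})^{-1}E_{f\Phi}w,\qquad
\cH''(u)[w,w]=E_{ff}[w,w]+\langle E_{f\Phi}w,(-E_{\Phi\Phi})^{-1}E_{f\Phi}w\rangle .
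$$
The form $-E_{\Phi\Phi}$ is uniformly elliptic. Both it and $E_{ff}$ are local forms in the
gradients, with coefficients depending smoothly on $(\nabla u,\Phi_u,\nabla\Phi_u)\in L^\infty$.
The same holds for $E_{f\Phi}[w,\Psi]$, except for the two terms
$$
-\int\tilde\Psi\,{\rm div}\,w-\int\tilde\Psi\,{\rm cof}\nabla u:\nabla w,\qquad
\tilde\Psi=\sum_z\Psi_z\kappa_z .
$$
The second is linear in $u$, and an integration by parts bounds it by
$C\sup|u|\,\|\nabla\Psi\|\|\nabla w\|$. The first does not depend on $u$, and it is
$\lesssim\|\nabla\Psi\|\|w\|_D$ by the formula for $\cH''(0)$. The assertions follow. \epf

\subsection{Construction from Brownian motion}

Put $\varepsilon=\lambda^{C_0}\beta^{-1/2}$, with $C_0$ a large constant fixed below. On the convex
set of $u$ with mean zero and $\tn u\le3\varepsilon$, define $V(u)=D^{-1}\nabla\cH(u)-u$. By
(\ref{der}) its Lipschitz constant for $\|\cdot\|_D$ is $\lesssim\varepsilon$. Extend $V$ to all
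$u$ of mean zero by Kirszbraun's theorem. Average the extension over the symmetries of $\Lambda$
to make it equivariant, and let it ignore the mean of $u$.

Let $W_t(z)$ be independent planar Brownian motions, one for each site of a period. We use the
time interval $[0,T]$, where
$$
T=L^{1/2}/\beta,\qquad\tau:=T-t,
$$
and write $\E_t$ for the conditional expectation at time $t$.

\begin{proposition}\label{ref}
There is a random field $u$, an equivariant functional of $W$, such that
\begin{equation}\label{EL}
u=W_T+\int_0^T\bar a_t\,dt,\qquad\bar a_t=-\beta\,\E_t\big[D(u+V(u))\big].
\end{equation}
It has the following properties.

{\rm(i)} Under Cameron--Martin shifts of $W$, its Lipschitz constant is at most $2\beta^{-1/2}$ for
$\|\cdot\|_D$, and at most $C\sqrt T$ for the $\ell^2$ norm.

{\rm(ii)} $\tn u\le\varepsilon/2$ outside an event of negligible probability.

{\rm(iii)} The covariance operator of $\bar a_t$ has norm $\lesssim\min(\beta,1/\tau)$.
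\end{proposition}

\pf Consider the equation
\begin{equation}\label{fix}
u=\int_0^T(1+\beta\tau D)^{-1}dW_t-\int_0^T\beta D(1+\beta\tau D)^{-2}\,\E_tV(u)\,dt .
\end{equation}
The integral of the norms of the operators in the last term is at most
$\int_0^T\min(2\pi\beta,1/\tau)\,d\tau\lesssim1$. So the right side is a contraction in
$(\E\|\cdot\|_D^2)^{1/2}$, and iteration produces an equivariant solution. The first term has
Lipschitz constants $\beta^{-1/2}$ and $\sqrt T$, and $\E_t$ does not increase Lipschitz constants.
This gives (i), where for the $\ell^2$ bound we use
$\int_0^T\|\beta D^{1/2}(1+\beta\tau D)^{-2}\|\,d\tau\le2\sqrt{\beta T}$.

Put $u_t=\E_tu$ and $V_t=\E_tV(u)$. Both vanish at $t=0$ by symmetry. Integrating (\ref{fix}) by
parts in $t$ gives $(1+\beta\tau D)\,du_t=dW_t-\beta\tau D\,dV_t$. This is the same as
$du_t=dW_t+\tau\,d\bar a_t$, which is (\ref{EL}). It also gives
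\begin{equation}\label{da}
d\bar a_t=-\beta D(1+\beta\tau D)^{-1}(dW_t+dV_t).
\end{equation}
By stationarity, different Fourier modes are uncorrelated. By (i) and the Gaussian Poincar\'e
inequality, each normalized mode of $D^{1/2}V(u)$ has variance $O(1/\beta)$. It\^o's isometry in
(\ref{da}) now gives (iii).

Finally, (i) and (\ref{sup}) show that each $u(z)$ and each $\varphi'_u(x)$ is centred and
sub-Gaussian with variance $\lesssim1/\beta$. (The mean of $u$ has variance $T/L^2$.) Since
$|\nabla\varphi_u'|\lesssim\sup|u|$, a union bound over a net gives (ii) for large $C_0$. \epf

Let $\bar u=u$ if $\tn u\le\varepsilon$, and $\bar u=0$ otherwise. All moments of $u$ are bounded
by powers of $L$. Hence exchanging $u$ with $\bar u$, or $D(u+V(u))$ with
$F:=\nabla\cH(\bar u)$, changes the expectations below by negligible amounts per site, which we do
not display. The free energy per particle of this crystal, measured from $\beta w_\triangle$, is
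\begin{equation}\label{FL}
\mathcal F_L=\frac12\,\E\int_0^T|\bar a_t(0)|^2dt+\frac\beta{L^2}\,\E\cH(\bar u)-\log2\pi T=\tilde O(1).
\end{equation}

\subsection{Local estimates}

Let $\bar\Phi$ be $\Phi_{\bar u}$ shifted so that its spatial mean is a constant $p$, and put
$$
\Gamma_{z,z'}=\frac{\partial e_z}{\partial f(z')}({\rm id}+\bar u,\bar\Phi),\qquad
\Gamma^0_{z,z'}=\frac{\partial s_z}{\partial f(z')}({\rm id}).
$$
Their sums over $z'$ vanish, and $\sum_z\Gamma_{z,z'}=F(z')$. By symmetry the matrix
$\sum_{z'}\E(\Gamma-\Gamma^0)_{z,z'}\otimes(z'-z)$ is a multiple of the identity, and the constant
$p$ contributes $-p$ to this multiple. We choose $p$ so that the matrix vanishes. Then
$\|\bar\Phi\|_{W^{1,\infty}}\lesssim\varepsilon$ and $|\Gamma-\Gamma^0|\lesssim\varepsilon$.

Call a stationary field $X$ {\it tame} if ${\rm Var}\sum_zb(z)X(z)\lesssim\varepsilon^2\sum_zb(z)^2$
for every $b$. Let $H^{-1}$ be dual to the Dirichlet norm, either on functions of mean zero or on
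functions supported in a disk of radius $L^{1/5}$. In both cases the Green function is $O(\lambda)$
on the diagonal, so a centred tame field satisfies
\begin{equation}\label{Hm}
\E\|bX\|_{H^{-1}}^2\lesssim\varepsilon^2\sum_zb(z)^2 .
\end{equation}
Because of the long range of the Coulomb force, $\bar\Phi$ need not be tame. The next result
isolates this effect.

\begin{proposition}\label{tame}
For each $j$, the field $z\mapsto\Gamma_{z+j,z}$ is the sum of a tame field and a convolution
$K_j*F$ with $\sum_z|K_j(z)|^2\lesssim1$.
\end{proposition}

\pf We use the Gaussian Poincar\'e inequality together with Proposition \ref{ref}(i), after
inserting a Lipschitz cutoff in $\tn u$ whose effect is negligible. By Proposition \ref{hess},
local Lipschitz functions of $(\nabla\bar u,\nabla\bar\Phi)$ are tame. If $X$ is a local linear
function of $\nabla\bar u$, the derivative of $\sum_zb(z)\bar\Phi_zX(z)$ in a direction $w$ is
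$\lesssim(\varepsilon\|b\|+\|bX\|_{H^{-1}})\|w\|_D$. So by (\ref{Hm}) the field $\bar\Phi_zX(z)$ is
tame as well. It follows that
$$
\Gamma_{z,z'}=X_{z,z'}-\bar\Phi_z\int\kappa_z\nabla\kappa_{z'},
$$
where $X_{z,z+j}$ is tame for each $j$, and $\sum_{z'}X_{z,z'}=0$.

Sum over $z$. This expresses $F$ as a sum of differences of tame fields, plus an operator with
symbol $ik+O(|k|^2)$ applied to $\bar\Phi_z$. Hence for $0<|k|<c$ the Fourier transform of
$\bar\Phi_z$ is that of a tame field, plus $O(1/|k|)$ times that of $F$. The modes $|k|\ge c$ are
tame because differences of $\bar\Phi_z$ are tame, and the zero mode is deterministic. The sum of
$L^{-2}|k|^{-2}$ over $k\ne0$ is $O(\lambda)$. \epf

Equation (\ref{EL}) says that the first variation of the free energy vanishes. We now show that it
stays small when restricted to a disk, whatever the size of the disk. From here on the filtration
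may be any one for which $W$ is a Brownian motion.

\begin{proposition}\label{flux}
Let $10R\le d\le L^{1/5}$. Let $0\le\vartheta\le1$ be supported in $B(0,d)$ with
$|\nabla\vartheta|\lesssim1/d$, and put $\chi=\vartheta^2$. Suppose that on the support of
$\vartheta$ we have $w=w_0+\int_0^T\dot w_t\,dt$, with $w_0$ deterministic and $\dot w$ adapted.
Put
$$
[w]^2=\E\Big(\|\nabla(\vartheta w)\|^2+\sup_{B(0,2d)}|w|^2\Big),\qquad
\mathcal G=\E\sum_z\chi(z)\int_0^T|\dot w_t(z)|^2dt .
$$
Then
$$
\E\sum_z\chi(z)\Big(\int_0^T\bar a_t(z)\cdot\dot w_t(z)\,dt
+\beta\sum_{z'}(\Gamma-\Gamma^0)_{z,z'}\cdot w(z')\Big)
=\tilde O\big(\beta\varepsilon[w]+\sqrt{\mathcal G}\big).
$$
\end{proposition}

\pf The kernel $\E\Gamma-\Gamma^0$ is $\tilde O(\varepsilon)$, and its moments of order zero and
one vanish. Summation by parts turns its contribution into a local bilinear form in $\nabla\chi$
and $\nabla w$, which is $\tilde O(\beta\varepsilon[w])$.

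For $\mathring\Gamma=\Gamma-\E\Gamma$ insert
$$
\chi(z)=\chi(z')+2\vartheta(z')\big(\vartheta(z)-\vartheta(z')\big)+\big(\vartheta(z)-\vartheta(z')\big)^2 .
$$
The first term gives $\beta\,\E\langle F,\chi w\rangle$. By (\ref{EL}) and adaptedness this equals
$-\E\int\langle\bar a_t,\chi\dot w_t\rangle dt$, and cancels the drift term. The third term gives
$\tilde O(\beta\varepsilon[w])$.

In the second term fix $j=z-z'$ and put $b(z')=\vartheta(z'+j)-\vartheta(z')$, so that
$\sum b^2\lesssim1$. Apply Proposition \ref{tame}. The centred tame part gives
$\tilde O(\beta\varepsilon[w])$ by (\ref{Hm}). For the other part (\ref{EL}) gives
$$
\beta\,\E\langle b\,K_j*F,\vartheta w\rangle=-\E\int_0^T\langle b\,K_j*\bar a_t,\vartheta\dot w_t\rangle\,dt .
$$
This is $\tilde O(\sqrt{\mathcal G})$, because $\int_0^T\E|K_j*\bar a_t|^2dt\lesssim1$ by
Proposition \ref{ref}(iii). \epf

The last estimate says that two crystals driven by the same noise in a disk nearly agree there.

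\begin{proposition}\label{two}
Let $10R\le d\le L^{1/5}/3$. Let $W$ and $W'$ be Brownian fields for the same filtration. Suppose
that on $B(0,3d)$ the vector $W'(z)$ is $W(z)$ turned through a fixed angle $\alpha$. Then
$$
\E\int_{B(0,2d)}\Big(|\nabla(\bar u-\bar u')|^2+|\nabla(\bar\Phi-\bar\Phi')|^2\Big)
\lesssim\varepsilon^2(1+\alpha^2d^2).
$$
\end{proposition}

\pf If every $W(z)$ is turned through $\alpha$, the first term of (\ref{fix}) changes by
$O(\alpha^2L^2/\beta)$ in $\E\|\cdot\|_D^2$. By contraction so does the solution. Stationarity and
Proposition \ref{hess} then account for the term $\varepsilon^2\alpha^2d^2$, so we may assume
$\alpha=0$.

Take $\vartheta=1$ on $B(0,2d)$, supported in $B(0,3d)$. Put $w=\bar u-\bar u'$,
$\Psi=\bar\Phi-\bar\Phi'$ and $I^2=\E(\|\nabla(\vartheta w)\|^2+\|\nabla(\vartheta\Psi)\|^2)$.
Recall that $w$ and $\Psi$ are $\tilde O(\varepsilon)$ in $W^{1,\infty}$. Let $e_z$ and $e_z'$
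refer to the two crystals, and consider
$$
P=\E\sum_z\chi(z)\Big((\partial_fe_z-\partial_fe'_z)[w]-(\partial_\Phi e_z-\partial_\Phi e'_z)[\Psi]\Big).
$$
Integrate along the segment between the two crystals. The mixed derivatives cancel. The form
$-\partial_\Phi^2e_z$ is at least $c\int\kappa_z|\nabla\Psi|^2$, and $\partial_f^2e_z$ differs from
$s_z''({\rm id})$ by $\tilde O(\varepsilon)$. Near $z$, replacing $\vartheta(z)\nabla w$ by
$\nabla(\vartheta w)$ costs $\tilde O(\varepsilon/d)$, and likewise for $\Psi$. Hence (\ref{korn})
gives $P\ge cI^2-\tilde O(\varepsilon^2)$.

For an upper bound on the first half of $P$, apply Proposition \ref{flux} to both crystals with
$\dot w=\bar a-\bar a'$, and subtract. The drift terms give $\mathcal G$, which absorbs
$\sqrt{\mathcal G}$. So this half is $\lesssim\varepsilon I+\varepsilon^2$.

In the second half we may replace $\chi(z)\Psi$ by $(\chi(z)-\chi)\Psi$, because
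$\sum_z\partial_\Phi e_z=\sum_z\partial_\Phi e'_z=0$. The $H^1$ norm of this function on $B(z,2R)$
is $\lesssim\varepsilon(\vartheta(z)+1/d)/d$, and the functional applied to it has norm
$\lesssim|\nabla w|_z+|\nabla\Psi|_z$. So this half is also $\lesssim\varepsilon I+\varepsilon^2$.
Therefore $I\lesssim\varepsilon$. \epf

\section{Comparison with the perfect crystal}

\subsection{Patterns}

We sort configurations in $\mathcal M$ according to discrete data. Let $\mathsf b$ be the part of
$\cD(Y)$ that comes from bad cells. Let $r(x)$ be the smaller of $L^{1/5}$ and the distance from
$x$ to the bad cells, counting the cells outside $\Omega$ as bad.

By the Whitney covering lemma we can choose points $x_Q$, depending only on the set of bad cells,
with the following properties. They satisfy $r(x_Q)\ge\lambda^3$. With $d_Q=r(x_Q)/1000$, the disks
$B(x_Q,d_Q/4)$ cover $\{r\ge\lambda^3\}$, and the disks $B(x_Q,100d_Q)$ have bounded overlap. A bad
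cell gives rise to $O(1)$ disks on each dyadic scale, so their number is
\begin{equation}\label{m}
m\lesssim\mathsf b+NL^{-2/5}.
\end{equation}
Here and below $N$ is so large that boundary terms are absorbed by $NL^{-2/5}$.

Let $f_Q$ be a chart of radius $90d_Q$ at the particle nearest $x_Q$, chosen by a fixed rule. Give
the particle $f_Q(z)$ the label $(Q,z)$ when $|z|\le10d_Q$. If two charts label a common particle,
their radii differ by a factor less than $1.1$. By the uniqueness in Proposition \ref{chart}, their
labels are then related by a single translation and rotation of $\Lambda$.

Fix a lattice vector $z_Q$ with $d_Q/2\le|z_Q|\le d_Q$. From a net of mesh $1/L$ choose a rigid
motion $\iota_Q(z)=O_Qz+t_Q$ such that $t_Q$ approximates $f_Q(0)$, and the direction of $O_Qz_Q$
approximates that of $f_Q(z_Q)-f_Q(0)$.

The {\it pattern} of $Y$ consists of the bad cells, the motions $\iota_Q$, the lattice symmetries
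relating overlapping charts, and the number of unlabelled particles in each cell. Unlabelled
particles lie within $\lambda^3$ of a bad cell, so there are $\tilde O(\mathsf b+\sqrt N)$ of them.
Given the bad cells and their occupation numbers, there are at most
$\exp\tilde O(\mathsf b+NL^{-2/5})$ patterns. Summing cell by cell,
\begin{equation}\label{count}
\sum_{\rm patterns}e^{-\sqrt\beta\,\mathsf b}\le\exp(NL^{-1/3}).
\end{equation}

A pattern determines an index set for the particles, once the unlabelled ones in each cell are
ordered lexicographically. The configurations with that pattern thus form a bounded subset of
$(\mathbb R^2)^{|Y|}$, and the measure $dy/|Y|!$ becomes Lebesgue measure on it.

The pattern also determines a partition of unity. Let $0\le\theta\le1$ be smooth, equal to one on
$B(0,\frac12)$ and zero outside $B(0,1)$. In terms of the labels put
$$
\theta_Q(z)=\theta(z/d_Q),\qquad\vartheta_Q=\theta_Q\Big/\max\Big(1,\sum_{Q'}\theta_{Q'}^2\Big)^{1/2},
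\qquad\chi_Q=\vartheta_Q^2 .
$$
Then $|\nabla\vartheta_Q|\le C/d_Q$ and $\sum_Q\chi_Q\le1$. Call a particle {\it interior} if
$\sum_Q\chi_Q=1$ within label distance $3R$ of it. All but $\tilde O(\mathsf b+\sqrt N)$ particles
are interior.

\subsection{The cooled configuration}

Fix a pattern, the positions of the particles outside $\Omega$, and a bounded probability density
$\mu$ on the configurations with that pattern. For a labelled particle $i$ put
$y_i^0=\iota_Q(z)$, using one of its labels. For an unlabelled one let $y^0_i$ be the centre of its
cell.

F\"ollmer's theorem \cite{Fo,Le} provides Brownian motions $W$ and an adapted drift $a$ such that
$y=y^0+W_T+\int_0^Ta_t\,dt$ has law $\mu$, and such that $\frac12\E\int|a|^2$ is the relative
entropy of $\mu$ with respect to the law of $y^0+W_T$. In other words
\begin{equation}\label{ent}
\int\mu\log\mu=\frac12\,\E\int_0^T|a_t|^2dt-\frac{\E|y-y^0|^2}{2T}-|Y|\log2\pi T .
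\end{equation}

For each $Q$ take a copy of the crystal of Section 3. At the site $z$ with $|z|\le10d_Q$ drive it
by $O_Q^{-1}W(i)$, where $i$ has the label $(Q,z)$. At the remaining sites use new independent
Brownian motions. Turn its displacement and drift back by $O_Q$, and call the resulting fields
$\bar u_Q,\bar a_Q,\bar\Phi_Q$. Put
$$
y'=y-\sum_Q\chi_Q\bar u_Q,\qquad\Phi=\sum_Q\chi_Q\bar\Phi_Q,\qquad w_Q=y-\iota_Q-\bar u_Q .
$$
The Brownian motions cancel in $w_Q$, so it has the form required by Proposition \ref{flux}, with
$\dot w_Q=a-\bar a_Q$. We call $Y'=\{y_i'\}$ the {\it cooled configuration}. It is within
$\varepsilon$ of $Y$ and agrees with $Y$ near the bad cells, so $\cD(Y')\ge\mathsf b$.

\begin{proposition}\label{key}
For large $N$, uniformly in the pattern, the outside particles and $\mu$,
$$
\beta\,\E U+\int\mu\log\mu\ \ge\ N\big(\beta w_\triangle+\mathcal F_L-L^{-1/3}\big)
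+\frac{c_*}2\,\beta\,\E\cD(Y') .
$$
\end{proposition}

\pf Put $\Xi=\E\cD(Y')+NL^{-2/5}$. Both $m$ and the number of non-interior particles are
$\lesssim\Xi$. We shall show that all errors are $\tilde O(\beta\varepsilon\Xi)$.

\smallskip{\it Step 1: rigidity.} Let $\cD_Q$ be the part of $\cD(Y')$ in $B(x_Q,20d_Q)$. On the
label disk of $Q$ the integral of ${\rm dist}^2(\nabla y',SO(2))$ is at most $C\cD_Q$. By the
theorem of \cite{FJM} there is a rigid motion $\iota$ with $\|\nabla(y'-\iota)\|^2\le C\cD_Q$, and
hence, for a suitable translation, $\sup|y'-\iota|^2\lesssim\cD_Q$. Comparing at the labels $0$ and
$z_Q$ lets us replace $\iota$ by $\iota_Q$:
\begin{equation}\label{rig}
\|\nabla(y'-\iota_Q)\|^2+\sup|y'-\iota_Q|^2\lesssim\cD_Q+\varepsilon^2 .
\end{equation}

Write $\|\cdot\|_Q$ for the $L^2$ norm on the labels $|z|\le2d_Q$, and $Q\sim Q'$ if two such disks
meet. After their labels are identified, the frames of $Q\sim Q'$ differ by a deterministic angle
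$\alpha$. By (\ref{rig}), $\alpha^2d_Q^2\lesssim\E(\cD_Q+\cD_{Q'})+\varepsilon^2$. Equivariance and
Proposition \ref{two} therefore give
\begin{equation}\label{ov}
\sum_{Q\sim Q'}\E\Big(\|\nabla(\bar u_Q-\bar u_{Q'})\|_Q^2+\|\nabla(\bar\Phi_Q-\bar\Phi_{Q'})\|_Q^2\Big)
\lesssim\varepsilon^2\Xi .
\end{equation}
Let $\delta_Q=\sum_{Q'}\chi_{Q'}\bar u_{Q'}-\bar u_Q$, so that $w_Q=y'-\iota_Q+\delta_Q$. At
interior particles $\delta_Q=\sum_{Q'}\chi_{Q'}(\bar u_{Q'}-\bar u_Q)$, and everywhere
$|\delta_Q|\le2\varepsilon$. Hence
\begin{equation}\label{w}
\sum_Q\E\|\nabla\delta_Q\|_Q^2\lesssim\varepsilon^2\Xi,\qquad
\sum_Q\E\big(\|\nabla w_Q\|_Q^2+\sup|w_Q|^2\big)\lesssim\Xi .
\end{equation}

\smallskip{\it Step 2: the energy.} In (\ref{dual}) take for $\psi$ the function $\Phi$ carried to
the plane by the charts. Adding and subtracting $S(Y')$, and using (\ref{st}), we get
\begin{equation}\label{E0}
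U\ge N(w_\triangle-2L^{-1})+c_*\cD(Y')+\sum_i\big(e_i(y,\Phi)-s_i(y')\big).
\end{equation}
The sum is over particles within label distance $3R$ of the support of some $\chi_Q$. Each term is
$\tilde O(\varepsilon)$, so non-interior particles contribute $\tilde O(\varepsilon\Xi)$.

Near an interior particle $i$ write $\Phi=\Phi^i+\sum_Qr_{Q,i}$, where
$$
\Phi^i=\sum_Q\chi_Q(i)\bar\Phi_Q,\qquad r_{Q,i}=(\chi_Q-\chi_Q(i))\bar\Phi_Q=\tilde O(\varepsilon/d_Q)
\ \text{ in }H^1 .
$$
Since $e_i$ is concave and quadratic in $\Phi$,
$$
e_i(y,\Phi)\ge\sum_Q\Big(\chi_Q(i)\,e_i(y,\bar\Phi_Q)+\partial_\Phi e_i(y,\Phi^i)[r_{Q,i}]
-\tilde O(\varepsilon^2/d_Q^2)\Big),
$$
the sum being over the charts with $\chi_Q\not\equiv0$ near $i$. In the middle term replace
$(y,\Phi^i)$ by $(\iota_Q+\bar u_Q,\bar\Phi_Q)$. The error is
$\lesssim(\varepsilon/d_Q)(|\nabla w_Q|_i+|\nabla(\Phi^i-\bar\Phi_Q)|_i)$, and its expected total
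is $\lesssim\varepsilon\Xi$ by (\ref{ov}) and (\ref{w}). By stationarity, the expectation of the
new term has the form $\sum_jc_j(\chi_Q(i+j)-\chi_Q(i))$. Its sum over all sites of the chart is
zero, so its sum over interior particles and all charts is $\tilde O(\varepsilon\Xi)$.

Next consider $f\mapsto e_i(f+\bar u_Q,\bar\Phi_Q)-s_i(f)$. This function and its first two
derivatives are $\tilde O(\varepsilon)$, because it vanishes when $\bar u_Q$ and $\bar\Phi_Q$ do.
Expand it at $f=\iota_Q$, where $s_i=0$, and evaluate at $f=y-\bar u_Q$:
$$
e_i(y,\bar\Phi_Q)-s_i(y-\bar u_Q)=e_i(\iota_Q+\bar u_Q,\bar\Phi_Q)
+\sum_j(\Gamma_Q-\Gamma_Q^0)_{i,j}\cdot w_Q(j)+\tilde O\big(\varepsilon|\nabla w_Q|_i^2\big).
$$
Also, since $y-\bar u_Q=y'+\delta_Q$,
$$
s_i(y-\bar u_Q)-s_i(y')=\sum_j(\Gamma^0_Q)_{i,j}\cdot\delta_Q(j)
+\tilde O\big((|\nabla w_Q|_i+|\nabla\delta_Q|_i)|\nabla\delta_Q|_i\big).
$$
The linear term here has mean zero, because $\Gamma_Q^0$ is deterministic and $\E\bar u_{Q'}=0$.
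By (\ref{w}) both remainders have expected total $\tilde O(\varepsilon\Xi)$. So the expectation of
the sum in (\ref{E0}) is at least
\begin{equation}\label{E1}
\sum_{Q,i}\chi_Q(i)\Big(\frac{\E\cH(\bar u)}{L^2}+\E\sum_j(\Gamma_Q-\Gamma^0_Q)_{i,j}\cdot w_Q(j)\Big)
-\tilde O(\varepsilon\Xi).
\end{equation}
We have restored the non-interior particles, each of whose terms is $\tilde O(\varepsilon)$.

\smallskip{\it Step 3: the entropy.} At each particle,
\begin{equation}\label{E2}
\tfrac12|a|^2\ge\sum_Q\chi_Q\Big(\tfrac12|\bar a_Q|^2+\bar a_Q\cdot\dot w_Q+\tfrac12|\dot w_Q|^2\Big).
\end{equation}
By (\ref{rig}) and $d_Q\le L^{1/5}$ we have $\E|y-y^0|^2\lesssim L^{2/5}\Xi$, so the middle term of
(\ref{ent}) is $\tilde O(\Xi)$.

Now add (\ref{ent}) to $\beta$ times the expectation of (\ref{E0}). The first terms of (\ref{E1})
and (\ref{E2}) combine with $-|Y|\log2\pi T$ to give $N\mathcal F_L+\tilde O(\Xi)$. For each $Q$
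the terms linear in $w_Q$ form the expression estimated in Proposition \ref{flux}. The last term of
(\ref{E2}) gives $\frac12\mathcal G_Q$, which absorbs $\tilde O(\sqrt{\mathcal G_Q})$ at a cost
$\tilde O(1)$. Finally $\sum_Q[w_Q]\lesssim\Xi$ by (\ref{m}) and (\ref{w}). Altogether
$$
\beta\,\E U+\int\mu\log\mu\ge N(\beta w_\triangle+\mathcal F_L)+c_*\beta\,\E\cD(Y')-\tilde O(\beta\varepsilon\Xi).
$$
Since $\tilde O(\varepsilon)\le c_*/2$ and $\beta\le L^{1/100}$, the result follows. \epf

\begin{proposition}\label{upper}
Let $\mathcal A\subset\mathcal M$ be an event, and $t\ge0$. Suppose that $\E\cD(Y')\ge tN$ whenever
$\mu$ is supported in $\mathcal A$. Then for large $N$ the contribution of $\mathcal A$ to $Z_N$ is
at most
$$
\exp\Big(-N\big(\beta w_\triangle+\mathcal F_L-3L^{-1/3}+c_*\beta t/4\big)\Big).
$$
\end{proposition}

\pf Take for $\mu$ the normalized restriction of $e^{-\beta U}$ to $\mathcal A$ and to one pattern.
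The left side in Proposition \ref{key} is then minus the logarithm of the normalization. Use half
of the last term there, with (\ref{count}), to sum over patterns. The outside particles contribute
a factor at most $\exp\int_{\Omega^c}e^{-\beta\zeta}=e^{O(\sqrt N)}$. \epf

\section{Free energy}

We first check that the free energy of the perfect crystal is attained.

\begin{proposition}\label{lower}
We have $|A_\beta+\beta w_\triangle+\mathcal F_L|\le3L^{-1/3}$.
\end{proposition}

\pf The upper bound on $A_\beta$ is Proposition \ref{upper} with $t=0$. For the lower bound we use
the Gibbs variational principle.

Group the Voronoi hexagons of $\Lambda$ into blocks that are fundamental domains of $L\Lambda$, and
let $\Omega'$ be the union of the blocks contained in $\Omega$. In each block displace the lattice
points by an independent copy of $u$ conditioned on $\tn u\le\varepsilon$. Put the remaining
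$O(L\sqrt N)$ particles independently and uniformly in $\Omega\setminus\Omega'$. Their mean charge
cancels the background, so they contribute $o(N)$ to the energy and to the entropy.

By Girsanov's theorem and (\ref{EL}), the relative entropy of $u$ with respect to $W_T$ is at most
$\frac12\E\int|\bar a|^2$. The conditioning has negligible effect, so the entropy terms are bounded
as in (\ref{FL}). The short range energy of a block differs from its periodic value by
$\tilde O(L)$.

It remains to bound the last term of (\ref{split}), for $\Omega'$. It is at most
$\frac1{4\pi}\int|\mathbf E|^2$ for any field $\mathbf E$ with the same divergence as
$-\nabla\varphi$. The displacement changes the smeared charge by $-{\rm div}\,\mathbf P$, where
$$
\mathbf P(x)=\sum_zu(z)\int_0^1\eta(x-z-su(z))\,ds .
$$
For periodic $u$ the field $2\pi\mathbf P-\nabla(\varphi_u-\varphi_0)$ is divergence free. So it
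equals $\nabla^\perp h$, where $h$ is the sum of a periodic function of mean zero and a linear
function vanishing at the centre of the block. For $x$ in the block, $h(x)$ has Lipschitz constant
$\lesssim1$ as a function of $u\in\ell^2$. Its mean is $\tilde O(\varepsilon)$, because
$\E\mathbf P$ is $\Lambda$-periodic with mean zero. Proposition \ref{ref}(i) thus gives
$\E h(x)^2\lesssim T$.

Take
$$
\mathbf E=\mathbf E_0-2\pi\mathbf P+\sum_{\rm blocks}\nabla^\perp(\theta h).
$$
Here $\mathbf P$ is formed from the whole trial displacement, and $\theta$ cuts off within $3R$ of
the boundary of each block. The field $\mathbf E_0$ is that of the undisplaced lattice, whose
energy per particle is negligible as $N\to\infty$. Away from the boundary layers
$\mathbf E-\mathbf E_0$ is the periodic field, and each layer contributes $\tilde O(LT)$. So the
trial free energy per particle exceeds $\beta w_\triangle+\mathcal F_L$ by at most
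$\tilde O(\beta T/L)\le L^{-1/3}$. \epf

With $L=\lfloor\exp(\beta^{\gamma_0})\rfloor$, this says that defects of all kinds change the free
energy by a stretched exponentially small amount. The expansion follows by taking $L$ to be a power
of $\beta$.

\begin{theorem}\label{T1}
There are constants $c_1,c_2,\dots$ such that for every $K$, as $\beta\to\infty$,
$$
-A_\beta=\beta w_\triangle+\log\frac\beta{2\pi}+\frac12\big\langle\log\det D(k)\big\rangle
+\sum_{j=1}^{K-1}c_j\beta^{-j}+O(\beta^{-K}),
$$
where $D(k)$ is given by {\rm(\ref{Dk})}.
\end{theorem}

\pf Fix $K$, let constants depend on $K$, and take $\beta^{100}\le L\le\beta^{300K}$. Put
$\xi=\beta^{-1/2}$. Measure displacements in units of $\xi$ and time in units of $\xi^2$. Then
(\ref{fix}) reads
$$
u=u^{(0)}-\mathcal T\big[\xi^{-1}V(\xi u)\big],
$$
where the Gaussian field $u^{(0)}$ and the linear operator $\mathcal T$ depend only on $L$. By
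(\ref{der}), on the set $\tn{\xi u}\le\varepsilon$ we have a Taylor expansion
$\xi^{-1}V(\xi u)\sim\sum_{j\ge1}\xi^jV_j(u,\dots,u)$. Here $V_j$ is symmetric and $(j+1)$-linear,
with
$$
\|V_j(u_0,\dots,u_j)\|_D\lesssim\|u_0\|_D\,\tn{u_1}\cdots\tn{u_j},
$$
and the remainders obey the corresponding bounds. Define $u^{(1)},u^{(2)},\dots$ by inserting
$\sum\xi^ju^{(j)}$ and matching powers of $\xi$.

For $p\ge\lambda$, the $L^p$ norms of $\tn{u^{(j)}}$, of $L^{-1}\|u^{(j)}\|_D$, and of the operator
norm of the Malliavin derivative of $u^{(j)}$ into $\|\cdot\|_D$ are at most $p^{C_j}$. This is
proved by induction on $j$. The last two bounds follow from the estimate on $V_j$. The first then
follows from (\ref{sup}), a union bound, and the Gaussian inequality
$\|X-\E X\|_p\le C\sqrt p\,\|\nabla X\|_p$.

Taking $p=\lambda^2$, we see that $\sum_{j<2K}\xi^ju^{(j)}$ lies in the above set outside an event
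of negligible probability. So it solves the equation with an error $\tilde O(\xi^{2K}L)$ in
$(\E\|\cdot\|_D^2)^{1/2}$, and by contraction it is this close to $u$. By (\ref{da}), changing
$V(u)$ by $\delta V$ changes the drift by at most $(\E\|\delta V\|_D^2)^{1/2}$ in
$(\E\int|\cdot|^2)^{1/2}$, in the present units. We may therefore substitute in (\ref{FL}). Odd
powers of $\xi$ drop out under $W\mapsto-W$, and we obtain
$$
\mathcal F_L=\log\frac\beta{2\pi}+\sum_{j=0}^{K-1}c_j(L)\beta^{-j}+\tilde O(\beta^{-K}).
$$
The first coefficient is the Gaussian one,
$c_0(L)=\frac1{2L^2}\sum_k\log\det(D(k)+L^{-1/2})$, with $D(0)=0$. It tends to
$\frac12\langle\log\det D\rangle$.

Now put $L_t=\lceil t^{200K}\rceil$. By Proposition \ref{lower}, for $\beta\in[t,4t]$ the quantity
$-A_\beta-\beta w_\triangle-\log(\beta/2\pi)$ is within $O(t^{-K+1/2})$ of
$\sum_{j<K}c_j(L_t)\beta^{-j}$. Compare the polynomials for $t$ and $2t$ on $[2t,4t]$. Their $j$th
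coefficients differ by $O(t^{j-K+1/2})$. Hence along $t=2^n$ the coefficients converge at this
rate, and the expansion holds with error $O(\beta^{-K+1/2})$. Since $K$ is arbitrary, the theorem
follows. \epf

\section{Crystalline order}

Say that $x\in\mathbb R^2$ is {\it crystalline at range $\ell$} if there are a rotated and
translated copy $\Lambda'$ of $\Lambda$, and an injection of $\Lambda'\cap B(x,\ell+1)$ into the
particles, with two properties. The injection moves no point by more than $\beta^{-1/2+\nu}$, and
its image contains every particle in $B(x,\ell)$. The disks are open. Such a disk contains no
defect, and has a single orientation and a single positional phase.

An {\it observable of range $\ell$} is a function $\mathcal O$ of the configuration seen from one
particle. We require it to be rotation invariant, to be bounded by $1$, to depend only on the
particles within distance $\ell$, and to change by at most $s$ when all particles move by at most
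$s$. Its value at the particle $i$ is written $\mathcal O_i$.

\begin{theorem}\label{T2}
For every $\nu\in(0,\frac1{10})$ there are $\gamma>0$ and $\beta_0$ such that the following holds
for each $\beta\ge\beta_0$, with $\ell=\exp(\beta^\gamma)$. For large $N$, each of the two events
below has probability at least $1-e^{-c(\beta)N}$.

{\rm(i)} The points of $\Omega$ that are not crystalline at range $\ell$ occupy an area at most
$N/\ell$.

{\rm(ii)} For a given observable of range $\ell$, the average $N^{-1}\sum_i\mathcal O_i$ is within
$1/\ell$ of its expectation $\bar{\mathcal O}$ in the perfect crystal $\{z+\bar u(z)\}$ of
Section~3, with $L=\lfloor\exp(\beta^{2\gamma})\rfloor$.
\end{theorem}

\pf Take $\gamma=\gamma_0/2$, so that $\ell\le L^{1/20}$. By Propositions \ref{upper} and
\ref{lower} it is enough to show that $\E\cD(Y')\ge NL^{-1/4}$ for every $\mu$ supported where one
of the assertions fails.

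(i) Suppose that $B(x,30\ell)\subset\Omega$, and that the cells meeting this disk contribute less
than $1/\beta$ to $\cD(Y')$. Then none of them is bad for $Y'$, so $Y'$ has a chart of radius
$2\ell$ near $x$. As in Step 1 of Proposition \ref{key}, this chart is uniformly within
$\tilde O(\beta^{-1/2})$ of a rigid motion. Since $Y$ is within $\varepsilon$ of $Y'$, the point
$x$ is crystalline. So the non-crystalline area is at most $C\beta\ell^2\cD(Y')+o(N)$. If it
exceeds $N/\ell$, then $\cD(Y')\ge cN/(\beta\ell^3)\ge NL^{-1/4}$.

(ii) If $\chi_Q(i)>0$ and $d_Q\ge10\ell$, then $\mathcal O_i$ differs from its value on
$\iota_Q+\bar u_Q$ by $\tilde O(\|\nabla w_Q\|_{L^2(B(i,2\ell))})$. The latter value has expectation
$\bar{\mathcal O}$. The particles of $Y$ that are not interior, or that belong to a smaller chart,
number $\tilde O(\ell^2\Xi)$. By (\ref{w}) and the Cauchy--Schwarz inequality,
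$$
\Big|\E\sum_i\mathcal O_i-N\bar{\mathcal O}\Big|\lesssim\ell\sqrt{N\Xi}+\ell^2\Xi .
$$
Treat deviations of the two signs separately. The left side then exceeds $N/\ell$, so
$N\lesssim\ell^4\Xi$. This gives $\E\cD(Y')\ge NL^{-1/4}$. \epf

The result is not special to the disk. Lebl\'e and Serfaty \cite{LS} prove a large deviation
principle at speed $N$ for the empirical field, which is the law of the configuration seen from a
uniformly chosen point of the plasma. For every confining potential covered by their theorem, the
local states are described by the stationary minimizers of one free energy functional, dilated to
the local density. For (\ref{B}), their lower bound says that every neighbourhood of a minimizer of
density one has probability $e^{-o(N)}$.

\begin{proposition}
Let $\beta\ge\beta_0$. Under every stationary minimizer of density one of the free energy of
{\rm\cite{LS}}, the origin is crystalline at range $\exp(\beta^\gamma)$ with probability at least
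$1-\exp(-\beta^\gamma)$.
\end{proposition}

\pf The set $\mathcal C$ of configurations for which the origin is crystalline is closed in the
vague topology. So the laws giving $\mathcal C$ probability less than $1-1/\ell$ form an open set.
By Theorem \ref{T2}(i) the empirical field lies in this set with exponentially small probability.
It therefore contains no minimizer. \epf

In particular, in every such state the correlation of the bond orientation at two points stays
close to one up to distances $\exp(\beta^\gamma)$. Taking $\beta=2m$, the same holds for the
Laughlin state at filling $1/m$ when $m$ is large. Whether orientational order survives at all
distances is not decided by our method, which bounds the contribution of each defect but does not
include the dilute gas of defects in the reference crystal.

\end{document}
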